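\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\score}{sc}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\av}{av}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\pt}{\,\mathrm{pt}}
\newcommand{\doct}{\delta_{\mathrm{oct}}}
\newcommand{\Nd}{N_{\mathrm{def}}}
\newcommand{\half}{\tfrac12}

\begin{document}

\begin{abstract}
The Kepler conjecture describes a gas of hard spheres at infinite pressure.
Whether this gas has a phase transition at finite pressure is a long-standing
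open question. We prove a phase transition for convex particles arbitrarily
close to a ball. The particle is a ball with twenty-four small flat spots, and
all particles are parallel. At every large activity the gas has two
translation-invariant Gibbs measures, in which nearly all particles have
face-centered cubic surroundings, with two different orientations. The proof
combines the local density inequality of Hales and Ferguson with bounds on the
entropy of thermal motion.
\end{abstract}

\title{A Phase Transition for Nearly Spherical Hard Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $K\subset\R^3$ be a convex body, symmetric about the origin. A set
$\omega$ of points, called \emph{particles}, is a \emph{configuration} if no
two particles differ by an interior point of $K$. Equivalently, the bodies
$x+\half K$, $x\in\omega$, form a packing. The \emph{hard-core gas} with
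\emph{activity} $\lambda$ gives the configurations in a bounded region the
weight $\lambda^Nd\omega$. Here $N$ is the number of particles and
$d\omega=dx_1\cdots dx_N/N!$. A \emph{Gibbs measure} is a law on
configurations in $\R^3$ under which each bounded region has this
distribution, given the particles outside. There is only one when $\lambda$ is
small. The gas has a \emph{phase transition} if there is more than one for
some $\lambda$.

When $K$ is the unit ball $B$ we have the gas of hard spheres. It is expected
to freeze at large activity into the packing which Kepler conjectured, and
Hales and Ferguson proved, to be densest. No phase transition has been proved
for it in any Euclidean space.

We prove one for convex bodies as close to $B$ as we please. The precise
statement is Theorem~\ref{thm:main}. The ball itself is not covered.

\subsection{Earlier Work}
Phase transitions in the continuum are known for a mixture of two species
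\cite{Ru}, for plates with six allowed orientations \cite{DGJ}, for nonconvex
interlocking tiles \cite{BLRW}, and for specially chosen soft interactions
\cite{LMP,OAI}. Bowen, Michelen and Perkins recently treated hard disks in
the hyperbolic plane \cite{BMP}. We know of no earlier example for translates
of a single convex body in Euclidean space.

Local density inequalities have been used to prove crystallization of hard
particles confined to a lattice \cite{MSS,He}. In that setting there is no
elastic motion. Orientational order has also been proved for continuous
particles whose neighbor structure is prescribed, or has only isolated defects
\cite{Ga,HMR}. We must allow elastic motion together with arbitrary defects,
including dislocations and grain boundaries.

\subsection{The Score}
We use the following facts from the proof of the Kepler conjecture. Parts (a)
and (b) belong to its formulation and first steps \cite{HF,H3}, and are
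reviewed in \cite[Sections 1 and 3]{Fe}. Part (c) is
\cite[Theorems 1.6 and 1.7]{Ha}. The pentahedral prism of \cite{Fe} is one of
its cases. As usual $\doct$ is the density of the regular octahedron, and
$1\pt$ is the score of the regular tetrahedron.

\begin{thm}[Hales and Ferguson]\label{thm:HF}
A saturated packing of balls of radius one determines a decomposition of space
into simplices and $V$-cells, and a score $\score(v)$ at each center $v$. The
score depends only on the centers within a bounded distance.
\begin{enumerate}
\item[(a)] A piece $X$ of the decomposition contributes a total of
$4(-\doct\vol X+\frac13\sol X)$ to the scores of its centers. Here $\sol X$ is
the sum of its solid angles at these centers.
\item[(b)] The score is a sum over standard clusters. A quasi-regular
tetrahedron scores at most $1\pt$, and a quad cluster at most $0$.
\item[(c)] The score is continuous on the compact space of decomposition
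stars, and is at most $8\pt$. If it equals $8\pt$, then the centers within
$2.51$ of $v$ form the kissing arrangement of the face-centered cubic or the
hexagonal close packing.
\end{enumerate}
\end{thm}

\section{The Flattened Ball}
Let $\Lambda=\Lambda^+$ be a face-centered cubic lattice with minimal distance
$1$. Let $S^+$ be its twelve shortest vectors, and let $v_0=1/\sqrt2$ be its
volume per point. Let $\theta$ be the reflection in the first coordinate, and
put $\Lambda^-=\theta\Lambda^+$ and $S^-=\theta S^+$. We orient $\Lambda$ so
that
\begin{equation}\label{eq:generic}
\text{no $a\in S^+$ has a zero coordinate, and }
\langle a,b\rangle\ne\half\text{ for }a\in S^+,\ b\in S^-.
\end{equation}
Almost every orientation will do. The sets $S^+$ and $S^-$ are then disjoint.

A \emph{flattened ball} is a convex body $K$ with $B\subset K\subset1.1B$,
symmetric about the origin and under $\theta$, whose boundary meets $B$
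exactly in $S^+\cup S^-$ and is flat near each of these points. An example,
for any $0<\rho\le0.1$, is
\[
\{x:\ |x|\le1+\rho,\ \langle a,x\rangle\le1\text{ for all }a\in S^+\cup S^-\}.
\]
There are also smooth examples and polytopes arbitrarily close to $B$.

\begin{thm}\label{thm:main}
Let $K$ be a flattened ball and let $\eta_0>0$. For all sufficiently large
$\lambda$, the hard-core gas has a translation-invariant Gibbs measure in
which a fraction at least $1-\eta_0$ of the particles $x$ have a neighbor
within $\eta_0$ of each point of $x+S^+$. Its mirror image is also a Gibbs
measure, and is different when $\eta_0$ is small. In particular the gas has a
phase transition.
\end{thm}

The proof has five steps.
\begin{enumerate}
\renewcommand{\theenumi}{\Roman{enumi}}
\item A local density function which charges a fixed amount for each defect
(this section).
\item Bounds on the entropy of a crystal without defects
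(Section~\ref{sec:linear}).
\item An upper bound on the weight of arbitrary configurations
(Section~\ref{sec:upper}).
\item A construction which joins two crystals of the same orientation at small
cost (Section~\ref{sec:glue}).
\item A contour argument (Section~\ref{sec:contour}).
\end{enumerate}

\begin{remark}
At pressure $p$, a wall between the two orientations costs order $p$ per unit
area. So does a crack between two shifted copies of the same crystal. But a
shift can be spread over a layer of thickness much greater than $p$, where the
thermal gaps absorb it at cost $o(p)$. This works only if the two crystals
have the same strain and rotation up to $o(1/p)$. A rotation through the angle
$1/p$ costs only $1/p$ per particle, which dictates the precision of step III.
For the ball, rotation is free and the method fails.
\end{remark}

\subsection{Sound Sites}
Fix a small $\delta_0>0$. In particular, a vector $v$ within $\delta_0$ of
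$a\in S^\pm$ avoids the interior of $K$ exactly when $\langle a,v\rangle\ge1$.
The constants $c,C>0$ depend only on $K$ and $\delta_0$. Exponents called $C$,
and factors $C$ which multiply $\delta_0$, are absolute.

A particle $x$ is \emph{regular}, with sign $\pm$, if exactly twelve other
particles lie within $1.25$ of it, one within $\delta_0$ of each point of
$x+S^\pm$. A \emph{site} is a unit cube centered at a point of $\Z^3$. It is
\emph{sound} if there are particles within distance $20$ of it and all of them
are regular. Otherwise it is a \emph{defect}.

Neighboring regular particles have the same sign. Short circuits of neighbors
close up as in $\Lambda$, since two particles cannot be close together. Thus
near a sound site the particles are the vertices of a slightly deformed copy
of the honeycomb of tetrahedra and octahedra. A sound site has a sign, and
adjacent sound sites have the same sign.

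\subsection{A Local Density Function}
Let $X$ be a nearly regular tetrahedron or octahedron, and let $X_0$ be the
regular one with unit edges. Define the \emph{excess}
\[
\ex X=\vol X-\vol X_0-\frac{\sol X-\sol X_0}{24\doct}.
\]
Both polyhedra are infinitesimally rigid, so this is a smooth function of the
numbers $\xi_e=|e|-1$, where $e$ runs over the edges. By symmetry and scaling,
\begin{equation}\label{eq:ex}
\ex X=\alpha_X\sum_e\xi_e+q_X(\xi),
\end{equation}
where $q_X$ vanishes to second order. The coefficient $\alpha_X$ is $v_0/12$
for a tetrahedron and $v_0/6$ for an octahedron. Each edge of the honeycomb
lies in two cells of each kind, so its total coefficient is $v_0/2$.

We work on a large cubic torus $T$ of even side.

\begin{lem}\label{lem:H}
There are a constant $r_0$ and a function $H(z)$ of the particles within $r_0$
of the site $z$, covariant under $\Z^3$ and $\theta$, with these properties.
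\begin{enumerate}
\item $0\le H(z)\le C$, and $\sum_zH(z)=|T|-v_0N$.
\item Within distance $3$ of a sound site, $H(z)$ is the total excess of the
cells with centroid in $z$.
\item The sum of $H$ within distance $r_0$ of a defect is at least $c$.
\end{enumerate}
\end{lem}

\begin{proof}
A configuration is a packing of balls of diameter one. We saturate it by a
local rule. Divide space into cubes of side $1/2$, colored periodically with
$64$ colors. Going through the colors in order, add to each closed cube the
lexicographically first point at distance at least $1$ from all centers
present, if there is one. Settle any choices in the decomposition by a local
rule as well.

Give each center the amount $(8\pt-\score)/(32\doct)$, with the score computed
at twice our scale. Give each added center a further $v_0$. These amounts are
nonnegative and bounded. Their sum is $|T|-v_0N$, by
Theorem~\ref{thm:HF}(a) and the identity $16\pi/3-8\pt=16\sqrt2\doct$.

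Now consider a cell $X$ such that all particles within distance $10$ are
regular. No center has been added near it. If $X$ is a tetrahedron, it is a
quasi-regular tetrahedron of the decomposition. If $X$ is an octahedron, it is
filled by quarters and by parts of the $V$-cells of its own vertices, and
these form the quad clusters at its vertices. At such a vertex,
$8\pt-\score$ is a sum of eight terms $1\pt-\score$ for the tetrahedra and six
terms $-\score$ for the octahedra. Each term is nonnegative by (b). Move the
terms which belong to $X$ to its centroid. By (a) they add up to $\ex X$.

Let $H(z)$ be the amount now lying in $z$, averaged over the translates and
mirror images of our rules. Then (1) and (2) hold.

Near a defect there is either an added center, or an irregular particle with
no added center within distance $2$. In the second case the score is bounded
away from $8\pt$. Otherwise (c) would give, in the limit, a kissing
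arrangement of twelve unit vectors outside the interior of $K$. These lie in
$S^+\cup S^-$. The contact graph of the arrangement is connected, so by
\eqref{eq:generic} it is $S^+$ or $S^-$. The particles would then eventually
be regular. This proves (3).
\end{proof}

\subsection{Parameters}
Let $n$ be the least power of two above $(\log\lambda)^4$.
Section~\ref{sec:linear} defines a number $\sigma=O(\log n)$. Define
$p\sim\half\log\lambda$, $\zeta$ and $P$ by
\[
\lambda=\zeta e^{2p},\qquad \zeta=p^3e^{-\sigma+3/(2p)},\qquad P=2p/v_0 .
\]
On the torus, $\lambda^N$ is then a constant times
$\zeta^N\exp(-P\sum H)$. With a small absolute $\beta>0$, put
\begin{gather*}
J=\log^2p,\qquad m=p^\beta,\qquad \delta=1/m,\qquad k=m^{1000},\qquad
r=k^{C_1+1},\\
h=mp,\qquad R=m^2p,\qquad \ell=m^{13}p,\qquad L=m^{11}p^2,\qquad
\kappa=m^{-10}p^{-2}.
\end{gather*}
The exponent $C_1\ge1$ comes from Lemma~\ref{lem:stable}. We take $\beta$ so
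small that every fixed power of $r$ occurring below is at most $p^{1/100}$.
Lengths are rounded to powers of two. The side of $T$ is a multiple of $L$,
and is large in terms of $\lambda$. The symbol $o(1)$ refers to
$\lambda\to\infty$, uniformly in the regions and configurations and in the
parameter $t$ below.

Write $a_*=(1+\frac1{2p})a$ and $\Lambda_*^\pm=(1+\frac1{2p})\Lambda^\pm$.
This is the lattice at its thermal spacing.

\subsection{Calm Sites}
Let $\Gamma$ be a translate of $\Lambda_*^\pm$. Given a configuration in a
region $U$, a site is \emph{aligned} with $\Gamma$ if the particles within
$10r_0$ of it arise by moving each point of $\Gamma$ at most $\delta$ and
discarding the points outside $U$. A site $z$ is \emph{calm}, with sign $\pm$,
if in the cube of side $R$ about $z$ all but a fraction $\delta$ of the sites
are aligned with one such $\Gamma$. Define the \emph{penalty}
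\[
\pi(z)=1\{z\text{ is a defect}\}+\kappa\,1\{z\text{ is not calm}\}.
\]

For a region $D$, let $H(D)$ and $\pi(D)$ be the sums over $D$, omitting terms
near the complement. The margin is $r_0$ for $H$, it is $3r_0$ for defects,
and it is $2R$ for calmness. The sums then depend only on the particles in
$D$. For $t\ge0$ put
\[
W(D)=PH(D)+t\pi(D).
\]
Let $\mu_t$ be the law $Z_t^{-1}\zeta^Ne^{-W(T)}d\omega$ on the torus, and let
$f=|T|^{-1}\log Z_t$. The hard-core gas is $\mu_0$. Every $\mu_t$ is invariant
under $\Z^3$ and $\theta$.

A \emph{polycube} is a union of boxes from a product grid whose spacings are
integers between $L/4$ and $L$. We write $|\partial U|$ for its surface area.
Its \emph{plaquettes} are the squares of a fixed grid of side $R/2$ which lie
in $\partial U$, at distance at least $R$ from the edges of the boxes. A
boundary square is \emph{flush}, with sign $\pm$, if all but a fraction
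$\sqrt\delta$ of the sites along it are aligned with one translate of
$\Lambda_*^\pm$. In a calm cube, all but a fraction $C\sqrt\delta$ of the
parallel positions of such a square are flush.

\section{The Contour Bound}\label{sec:contour}
We deduce the theorem from two auxiliary bounds, which are proved in
Sections~\ref{sec:upper} and~\ref{sec:glue}.

\begin{prop}\label{prop:upper}
There is $c_1>0$ such that for every polycube $D$, including $T$,
\[
\log\int\zeta^Ne^{-PH(D)+c_1p\,\pi(D)}\,d\omega
\le\frac{C|D|}{m^{12}p}+p^{2/3}|\partial D| .
\]
\end{prop}

\begin{prop}\label{prop:glue}
Fix a sign. Let $U$ be a polycube, and let $O$ be the set of points at
sup-distance more than $h$ from $U$. Fix configurations in $U$ and $O$. Let
$b$ be the area of those plaquettes for which the plaquette, or the square of
$\partial O$ facing it, is not flush with this sign. Then, integrating over
the particles between $U$ and $O$,
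\[
\log\int\zeta^Ne^{-W(T)}d\omega\ge-W(U)-W(O)-(p+t)\bigl(Cb+o(1)|\partial U|\bigr).
\]
Moreover, if $U$ is a cube of side $L$, the integral of $\zeta^Ne^{-W(U)}$
over the configurations with all plaquettes flush is at least $e^{-o(p)L^2}$.
\end{prop}

Divide $T$ into cubes of side $L$, called \emph{blocks}. Fix a small
$\epsilon>0$. A block is \emph{rough} if the sum of $\pi$ over it exceeds
$\epsilon L^2$.

In a block which is not rough, defects separate the sound sites of the two
signs. By the discrete isoperimetric inequality, one sign occupies at most
$C\epsilon^{3/2}L^3$ sites. We give the block the other sign. The same
argument shows that two such blocks with a common face have the same sign.
Since $\kappa L=m$, all but a fraction $C_2\epsilon^{3/2}+o(1)$ of the sites
of the block are calm with its sign.

Put $\eta=3C_2\epsilon^{3/2}$. Let $\cA^\pm$ be the event that a fraction at
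least $1-\eta$ of the sites of $T$ are calm with sign $\pm$. The constants $C$
below do not depend on $\epsilon$.

\begin{lem}\label{lem:piece}
Suppose that $\mu_t(\cA^+\cup\cA^-)\ge\half$. For a polycube $U$, let
$Z^\pm(U,b)$ be the integral of $\zeta^Ne^{-W(U)}$ over the configurations in
which the plaquettes not flush with sign $\pm$ have area at most $b$. Then
\[
\log Z^\pm(U,b)\le f|U|+C(p+t)(b+\eta|\partial U|),
\qquad f\ge-C\eta(p+t)/L .
\]
\end{lem}

\begin{proof}
By symmetry $\mu_t(\cA^\pm)\ge\frac14$. Let $\mu$ be $\mu_t$ conditioned on
$\cA^\pm$, and let $\mu_O$ be its marginal in $O$. Write $\Ent$ for minus the
mean logarithm of the density relative to $\zeta^Nd\omega$. Without the
hard-core restriction, this reference measure is a product over the sites.

Shearer's inequality \cite{CGFS}, applied to the translates of $O$, gives
$\Ent\mu_O\ge(|O|/|T|)\Ent\mu$. Since the terms of $W$ are nonnegative,
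\[
\Ent\mu_O-\E_\mu W(O)\ge\frac{|O|}{|T|}\bigl(\Ent\mu-\E_\mu W(T)\bigr)
\ge f|O|-\log4 .
\]
By translation invariance, a given square of $\partial O$ fails to be flush
with $\mu$-probability at most $\eta+C\sqrt\delta$. Jensen's inequality and
Proposition~\ref{prop:glue} therefore give
\[
f|T|\ge f|O|-\log4+\log Z^\pm(U,b)-C(p+t)(b+\eta|\partial U|).
\]
The layer between $U$ and $O$ has volume at most $Ch|\partial U|$, and
$f\le Cm^{-12}/p$ by Proposition~\ref{prop:upper}. This proves the first
bound. For the second, take $U$ to be a block and $b=0$, and use the last
assertion of Proposition~\ref{prop:glue}.
\end{proof}

We now prove the main result. The comparison of partition functions across a
contour follows the pattern of Pirogov--Sinai theory \cite{Za}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A \emph{contour} is a connected component of the rough blocks, where blocks
which touch are neighbors. It is \emph{long} if its diameter is at least a
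quarter of the side of $T$. Otherwise it is \emph{short}, and we may regard it
as lying in $\R^3$.

Let $\gamma$ be either one short contour or the union of all long contours.
In each face-connected component of its complement, the blocks touching
$\gamma$ have a single sign. For a short contour, this holds because those
blocks form a face-connected set \cite{Ti} and are not rough. In the other
case, join two of them by a path in the component, and divert the path along
the outer boundary of each short contour that it meets.

Assume that $\mu_t(\cA^+\cup\cA^-)\ge\half$. We bound the probability that a
given set $\gamma$, of $|\gamma|$ blocks, arises in one of these two ways. For
an integer $\tau\in[L/8,L/4]$, let $D$ be the $\tau$-neighborhood of $\gamma$
in the sup norm. Its complement is the union of polycubes $U^+$ and $U^-$,
which collect the components with boundary sign $+$ and $-$.

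The boundary of $D$ lies in blocks which are not rough. In such a block, all
but a fraction $C\eta$ of the grid cubes of side $R/2$ lie in a calm cube of
the right sign. Averaging over $\tau$, we find a value for which the
plaquettes of $U^\pm$ that are not flush with sign $\pm$ have area at most
$b=C\eta L^2|\gamma|$.

We have $W(T)\ge W(D)+W(U^+)+W(U^-)$ and $\pi(D)\ge\epsilon L^2|\gamma|$. For
fixed $\tau$ and fixed signs, the integral of $\zeta^Ne^{-W(T)}$ is thus at
most a product of three integrals. By Proposition~\ref{prop:upper}, the
logarithm of the integral over $D$ is at most
\[
-(c_1p+t)\epsilon L^2|\gamma|+o(p)L^2|\gamma| .
\]
By Lemma~\ref{lem:piece},
\[
\log\frac{Z^+(U^+,b)Z^-(U^-,b)}{Z_t}\le-f|D|+C\eta(p+t)L^2|\gamma|
\le C\eta(p+t)L^2|\gamma| .
\]
There are at most $L2^{C|\gamma|}$ choices of $\tau$ and the signs. Since
$\eta=3C_2\epsilon^{3/2}$, the probability is at most
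$\exp(-c\epsilon pL^2|\gamma|)$ when $\epsilon$ is small and $\lambda$ is
large.

At most $C^j$ contours of size $j$ contain a given block. Hence the
probability that there is a long contour tends to zero as $T$ grows. Also, a
given block lies in a short contour, or is enclosed by one, with probability
$o(1)$. In the absence of long contours, the remaining blocks all have the
same sign. By Markov's inequality we have shown, for every $t\ge0$, that
\begin{equation}\label{eq:boot}
\mu_t(\cA^+\cup\cA^-)\ge\half\quad\Longrightarrow\quad
\mu_t(\cA^+\cup\cA^-)\ge1-\eta .
\end{equation}

The probability in \eqref{eq:boot} is continuous in $t$. If $T$ is large, a
lattice very close to $\Lambda_*^+$ is periodic on $T$, and its small
perturbations are configurations with $\pi(T)=0$. So $\mu_t$ concentrates on
the event $\pi(T)=0$ as $t\to\infty$. This event is contained in
$\cA^+\cup\cA^-$. It follows from \eqref{eq:boot} that
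$\mu_0(\cA^+\cup\cA^-)\ge1-\eta$.

Let $\chi(z)$ be the sign of a calm site, and $0$ at other sites. Under
$\mu_0$, the average of $\chi$ over $T$ has mean square at least $1-5\eta$. By
translation invariance and Jensen's inequality, so does its average over any
box. As $T$ grows, the measures $\mu_0$ have a limit point which is an
invariant Gibbs measure with the same property. Its $\Z^3$-ergodic components
are Gibbs measures \cite{Ge}, and one of them has $(\E\chi)^2\ge1-5\eta$.
Reflect it if necessary, and average it over translations. In the resulting
Gibbs measure, all but a fraction $C(\eta+\delta)$ of the particles lie in
sites aligned with a translate of $\Lambda_*^+$. Choose $\epsilon$ small in
terms of $\eta_0$.
\end{proof}

\section{The Linear Model}\label{sec:linear}
The flat spots make the constraints between neighbors linear. The resulting
polytopes go back to Salsburg and Wood \cite{SW}. We study them by convexity,
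as is done for random surfaces \cite{Sh}.

Choose one vector from each of the six pairs $\pm a$ in $S^+$. For
$u\colon\Lambda\to\R^3$ and an edge $e=(x,x+a)$, put
\[
\nabla_au(x)=u(x+a)-u(x),\qquad g_e(u)=\langle a,\nabla_au(x)\rangle .
\]
Let $a_1,a_2,a_3$ be a basis of shortest vectors at mutual angles $60^\circ$.
Put $f_i=\langle2a_i,u\rangle$ and $s_{ij}=\nabla_if_j+\nabla_jf_i$. Each
$s_{ij}$ is an integer combination of nearby numbers $2g_e$, and
\begin{equation}\label{eq:rigid}
2\nabla_i\nabla_jf_l=\nabla_is_{jl}+\nabla_js_{il}-\nabla_ls_{ij}.
\end{equation}
Thus the $g_e$ control the second differences of $u$.

For real numbers $b_e$ on the edges of $\Lambda/n\Lambda$, let $V(b)$ be the
volume of the set of periodic $u$, modulo constants, with $g_e+b_e\ge0$ for
all $e$. The $g_e$ sum to zero along each line, so by \eqref{eq:rigid} this
set is bounded. We define
\[
\sigma=n^{-3}\log V(\half)-3 .
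\]
The set defining $V(\half)$ contains a cube of fixed side and has
$|u|\le Cn^3$ when $u(0)=0$. So $\sigma=O(\log n)$.

By the Brunn--Minkowski inequality $\log V$ is concave. Hence averaging $b$
over symmetries of the lattice can only increase $V$. Also $V$ is homogeneous
of degree $3(n^3-1)$. Together these give
\begin{equation}\label{eq:tangent}
\log V(b)\le\sigma n^3+\sum_eb_e+3 .
\end{equation}

We use three standard facts on log-concave laws (see \cite{LV}). A nonnegative
variable with mean $\mu$ exceeds $\tau\mu$ with probability at most
$e^{1-\tau}$. It is below $\tau\mu$ with probability at most $C\tau$. In
dimension one or two, the density is at most $C$ divided by the square root of
the determinant of the covariance.

Let $\nu_*$ be the uniform law on the periodic $u$ with mean in $[0,1]^3$ and
$0\le g_e+\half\le J$ for all $e$. By the first fact, the upper bounds remove
less than half of the volume. Each $g_e$ has mean zero by symmetry. We now
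write $\Ent$ for differential entropy. By Shearer's inequality, for every set
$G$ of vertices,
\begin{equation}\label{eq:marg}
\Ent(\nu_*|_G)\ge(\sigma+3)|G|-1 .
\end{equation}

\subsection{An Upper Bound}
A \emph{graph} $(G,E)$ is a nonempty set $G\subset\Lambda$ of diameter at most
$n/10$, with a set $E$ of lattice edges between its points. Put
$\cut=6|G|-|E|$.

\begin{lem}\label{lem:ent}
Let $l_e\ge0$. If $\nu$ is a law of fields on $G$ with $|u|\le n^6$ and
$g_e\ge l_e$ on $E$, then
\[
\Ent\nu\le\sigma|G|+\sum_{e\in E}(\E_\nu g_e-l_e)+C_0\cut\log p .
\]
\end{lem}

\begin{proof}
Place $G$ in $\Lambda/n\Lambda$. Take $u$ with law $\nu$ on $G$, and
independently with law $\nu_*$ on the complement $G'$. Call an edge
\emph{loose} if it meets $G$ and is not in $E$. Condition on the unit cubes
which contain the values of $u$ at the ends of the loose edges. This
information has entropy at most $C\cut\log p$.

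Put $b_e=-l_e$ on $E$ and $b_e=\half$ within $G'$. On a loose edge, the
information determines $g_e$ up to a constant, so we can choose $b_e$ with
$0\le g_e+b_e\le C$. The conditional entropy is at most $\log V(b)$. Since all
the $g_e$ sum to zero,
\[
\E\sum_eb_e=\E\sum_e(g_e+b_e)\le\sum_{e\in E}(\E_\nu g_e-l_e)+3|G'|+C\cut .
\]
Now apply \eqref{eq:tangent}, and subtract \eqref{eq:marg} for $G'$.
\end{proof}

\subsection{Stability}
Let $\cD(\nu)\ge0$ be the right side minus the left side of
Lemma~\ref{lem:ent}, with $l_e=0$.

\begin{lem}\label{lem:stable}
There is an absolute $C_1$ such that, if $|u|\le n^5$ and $0\le g_e\le J$ on
$E$,
\[
\sum_{e\in E}|\E_\nu g_e-\half|\le CJ|G|/k+k^{C_1}(\cD(\nu)+\cut).
\]
\end{lem}

\begin{proof}
Let $\nu'$ be the law of $u(x)+x/2$ on $G$ under $\nu_*$. Its mean values of
$g_e$ are $\half$, and $\cD(\nu')\le C\cut\log p$ by \eqref{eq:marg}.

Divide $\Lambda$ into parallelepipeds of side $k$. For each one whose vertices
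and edges all belong to the graph, define its \emph{core} to be its interior
vertices. At most $C(|G|/k+k^3\cut)$ vertices and edges of the graph lie
outside the cores. Let $\psi$ be the field outside the cores.

For a core $i$, let $F_i(\psi)$ be the convex set of its values allowed by
$0\le g_e\le J$ on the edges meeting it. The sum $\Sigma_i$ of these $g_e$
depends only on $\psi$. Put
\[
\cD_i(\psi)=\sigma|i|+\Sigma_i(\psi)+C_0\cut(i)\log p-\log\vol F_i(\psi).
\]
This is nonnegative, by Lemma~\ref{lem:ent} for the core. Subadditivity of
entropy gives
\begin{equation}\label{eq:Di}
\sum_i\E_\nu\cD_i\le\cD(\nu)+CJ(|G|/k+k^3\cut),
\end{equation}
and likewise for $\nu'$.

Let $\bar g_e(\psi)$ be the mean of $g_e$ on $F_i(\psi)$. For two fields
$\psi,\psi'$ put $F=F_i(\psi)$, $F'=F_i(\psi')$, and
\[
d_i=\log\vol\bigl(\half(F+F')\bigr)-\half\log(\vol F\vol F')\ge0 .
\]
We claim that, summing over the edges within the core,
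\begin{equation}\label{eq:core}
\sum_e|\bar g_e(\psi)-\bar g_e(\psi')|\le\cD_i(\psi)+\cD_i(\psi')+3+k^Cd_i .
\end{equation}
The left side is at most $6Jk^3$, so we may assume that $d_i$ is smaller than
any fixed power of $1/k$. We use the stability of the Brunn--Minkowski
inequality \cite[Theorem 1.2]{FMP}. In dimension $j$, if $d_i\le1/j$, it gives
a vector $v$ with
\[
\vol\bigl(F\mathbin\triangle(F'-v)\bigr)\le Cj^C\sqrt{d_i}\,\vol F .
\]
Here $j\le3k^3$, so we may take this to be at most $k^{-4}\vol F$. Then
$\bar g_e(\psi')-\bar g_e(\psi)=g_e(v)+O(Jk^{-4})$. On $F\cap(F'-v)$ we have
$g_e\ge\max(0,-g_e(v))$. Lemma~\ref{lem:ent}, applied to the uniform law on
this set, gives
\[
\sum_e\max(0,-g_e(v))\le\cD_i(\psi)+1 .
\]
In the same way the positive parts sum to at most $\cD_i(\psi')+1$. This
proves \eqref{eq:core}.

Couple the laws of $\psi$ under $\nu$ and $\psi'$ under $\nu'$ by optimal
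transport. The entropy of $\psi''=\half(\psi+\psi')$ is then at least the mean
of their entropies \cite{Mc}. Fill the cores of $\psi''$ uniformly and
independently, and call the resulting law $\nu''$. Since $F_i(\psi'')$
contains $\half(F+F')$,
\[
0\le\cD(\nu'')\le\half\bigl(\cD(\nu)+\cD(\nu')\bigr)-\sum_i\E d_i .
\]
With \eqref{eq:Di} and \eqref{eq:core}, this proves the desired bound for the
differences $\E_\nu\bar g_e-\E_{\nu'}\bar g_e$.

It remains to replace $\bar g_e$ by $g_e$. Let $I_i$ be the relative entropy
of the conditional law of core $i$, given $\psi$, with respect to the uniform
law. Resampling the cores uniformly shows that $\sum\E I_i\le\cD(\nu)$. By
Pinsker's inequality, the total error in core $i$ is at most
$CJk^3\sqrt{I_i}\le1+k^CI_i$. The same applies to $\nu'$.
\end{proof}

A \emph{chain} is a run of $r$ consecutive edges in one direction. Let $g_c$
be the average of $g_e$ along the chain $c$, and let
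$\Delta=\sum_c|g_c-\half|$, summed over the chains in $E$.

\begin{lem}\label{lem:moment}
Integrating over $|u|\le n^5$ and $0\le g_e\le J$,
\[
\log\int\exp\Bigl(-\sum_Eg_e+r^{-2}\Delta\Bigr)du
\le\sigma|G|+C\cut\log p+Cr^{-2}J|G|/k .
\]
The last term may be omitted if the term $r^{-2}\Delta$ is.
\end{lem}

\begin{proof}
Let $\nu$ be the normalized integrand. The left side equals
$\sigma|G|+C_0\cut\log p-\cD(\nu)+r^{-2}\E\Delta$.

Divide the chains into $r$ families, each without common edges. For one
family, condition on the signs of the numbers $g_c-\half$. This raises $\cD$
by at most $6|G|/r$ on average. Given the signs, $r$ times the sum of
$|g_c-\half|$ over the family is a signed sum of terms $g_e-\half$. Apply
Lemma~\ref{lem:stable} and average over the families. Since $r=k^{C_1+1}$,
\[
\E\Delta\le CJ|G|/k+k^{C_1}(\cD(\nu)+\cut).
\]
This gives the bound. The last statement follows from $\cD\ge0$.
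\end{proof}

\subsection{A Lower Bound}
\begin{lem}\label{lem:lower}
Let $\gamma=(\gamma_a)$ be six numbers close to $\half$, and let $G$ have
diameter at most $n/10$. The fields on $G$ with $|u|\le p^{0.9}$ and
$g_e+\gamma_a\ge0$ on all its edges form a set of volume at least
\[
\exp\Bigl(|G|\bigl(\sigma+\textstyle\sum_a\gamma_a-C|\gamma-\half|^{3/2}-p^{-1.1}\bigr)\Bigr).
\]
\end{lem}

\begin{proof}
We first prove
\begin{equation}\label{eq:smooth}
\log V(\gamma)\ge n^3\bigl(\sigma+\textstyle\sum_a\gamma_a-C|\gamma-\half|^{3/2}\bigr)-C .
\end{equation}
Take $u$ uniform in the polytope defining $V(\half)$, and put
$y_e=g_e+\half$. Each $y_e$ is log-concave with mean $\half$. So with
probability at least $\half$, the twelve values at a given vertex all exceed
$c$, and that vertex can move freely in a ball of fixed radius. If $e$ and
$e'$ have a common end, moving the other end of $e$ changes $y_e$ but not
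$y_{e'}$. Hence $(y_e,y_{e'})$ has covariance at least $c$ times the identity.
Its density is therefore bounded, as is that of $2y_{e'}-y_e$.

Let $e=(x,x+a)$. With all other values fixed, $u(x)$ can move parallel to $a$
in an interval, of length $X$ say. If $X\le\tau$, then one forward and one
backward edge at $x$ have $y\le\tau$. This has probability at most $C\tau^2$.
Let $M=\min2y_{e'}-y_e$, over the four edges $e'$ at $x$ which make an angle
$60^\circ$ with $e$. The interval ends at the constraint $e$ when $M>0$. So
the density of $y_e$ at zero is $\E(X^{-1};M>0)$. By symmetry and the pyramid
formula for the volume of a polytope, this density is $1-n^{-3}$.

Raising $b_e$ by $\tau$ lengthens the interval by $\tau$ if $M\ge\tau$. We
have
\[
\E\bigl(\log(1+\tau/X);\,M\ge\tau\bigr)
\ge\tau(1-\sqrt\tau)\,\E\bigl(X^{-1};\,M\ge\tau,\ X\ge\sqrt\tau\bigr)
\ge\tau(1-n^{-3}-C\sqrt\tau).
\]
Raise $b_e$ in this way for all $x\in2\Lambda$. These vertices move
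independently given the others. By Jensen's inequality, $\log V$ gains at
least $n^3/8$ times the amount above. Averaging over translations proves
\eqref{eq:smooth} when a single $\gamma_a$ is raised. Concavity extends it to
all $\gamma\ge\half$, and homogeneity to all $\gamma$ near $\half$.

Next we confine $u$. Imposing $g_e+\gamma_a\le J$ loses at most half of the
volume. Let $j$ be a power of two near $p^{0.4}$. For prescribed vectors
$z_x$, consider the volume of the remaining fields with $|u(x)-z_x|\le1$ for
all $x\in j\Lambda$. It is log-concave in $z$. It is invariant under
translations by $j\Lambda$ and under the addition of constants. So it is
largest at $z=0$, where it is at least $V(\gamma)n^{-C(n/j)^3}$. By
\eqref{eq:rigid}, these fields have $|u|\le CJj^2\le p^{0.9}$.

The set of periodic fields with $|u|\le p^{0.9}$ and $g_e+\gamma_a\ge0$ is
translation invariant. By Shearer's inequality, the volume of its projection
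to $G$ is at least its own volume to the power $|G|/n^3$.
\end{proof}

\section{The Upper Bound}\label{sec:upper}
We prove Proposition~\ref{prop:upper}. Fix a configuration in $D$, and
consider only sites more than $3r_0$ from the complement. Let $\Nd$ be the
number of defects.

A \emph{bond} joins two neighboring particles, at least one of them in a sound
site. If its vector $v$ is near $a\in S^\pm$, its \emph{gap} and \emph{tilt}
are
\[
g=p(\langle a,v\rangle-1)\ge0,\qquad \tau=p\,|v-\langle a,v\rangle a| .
\]
A chain consists of $r$ consecutive bonds in one direction. Its gap and tilt
are defined from the mean $v$ of their vectors. In both cases $\xi=|v|-1$
satisfies
\begin{equation}\label{eq:xi}
g+c\tau^2/p\le p\xi\le g+\tau^2/p .
\end{equation}
A bond is \emph{tame} if $g\le J$, and otherwise \emph{wild}. A chain is tame
if all its bonds are. Define
\begin{gather*}
\Theta=\sum_{\text{tame bonds}}g,\qquad
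\Delta=\sum_{\text{tame chains}}|g-\half|,\qquad
\Omega=\sum_{\text{chains}}\tau^2,\qquad
\Omega_1=\sum_{\text{bonds}}\tau^2,\\
Y=p\Nd+\sum_{\text{wild bonds}}g+\frac\Omega p+\frac{\Omega_1}{m^{13}p}.
\end{gather*}
The term $\Theta$ is the energy of the linear model. The surplus $Y$ will pay
for our errors.

\subsection{The Energy}
\begin{lem}\label{lem:energy}
We have
\[
PH(D)\ge\Theta+\frac{3N}{2p}+cY-\frac{CJ}p\Delta-\frac{C|D|}{m^{12}p}
-p^{2/3}|\partial D| .
\]
\end{lem}

\begin{proof}
By \eqref{eq:ex}, each bond contributes at least $p\xi-Cp\xi^2$ to $PH(D)$.
In particular $H$ dominates $c\sum\xi$ locally, and
\begin{equation}\label{eq:micro}
PH(D)\ge\Theta+c\Omega_1/p-CJ^2|D|/p .
\end{equation}
We will prove the lemma with the term $\Omega_1$ omitted from $Y$. Averaging
that bound with \eqref{eq:micro}, and giving \eqref{eq:micro} the weight
$m^{-13}$, then completes the proof.

The idea is to compute the energy with cells of edge $r$, whose edges are
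chains. Let $x$ be a particle far from all defects. The rhombohedron
$\mathcal R_j(x)$, spanned by $j$ steps in each basis direction, consists of
two tetrahedra and an octahedron with particles as vertices. Let
$\varepsilon_j(x)$ be their total excess after scaling by $1/j$. Let $A$ be a
set of particles farther than $Cr$ from the defects and from $\partial D$. We
claim that
\begin{equation}\label{eq:coarse}
\Bigl|\sum_{x\in A}\bigl(\varepsilon_1(x)-\varepsilon_r(x)\bigr)\Bigr|
\le r^C\sum\xi_e ,
\end{equation}
where $e$ runs over the bonds within $Cr$ of both $A$ and its complement.

Locally the $\mathcal R_1(x)$ cover space once, and the $\mathcal R_r(x')$
cover it $r^3$ times. Let $w(x,x')$ be
$r^{-3}\vol(\mathcal R_1(x)\cap\mathcal R_r(x'))$ minus its value in the
perfect lattice. The sum of $w$ over $x'$ is the volume term of
$\varepsilon_1(x)$. The sum over $x$ is the volume term of
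$\varepsilon_r(x')$. So in \eqref{eq:coarse} only pairs with exactly one
member in $A$ survive. At either scale the solid angles around a particle add
up to $4\pi$, so these too leave only boundary terms. The cells are rigid and
are glued along triangles. Hence a neighborhood of size $Cr$ is within
$r^C\sum\xi_e$ of a congruent copy of the lattice. This bounds the boundary
terms and proves \eqref{eq:coarse}.

We choose $A$ so that this error is small. Let $A_j$ be the sites within $Cjr$
of a defect or of $\partial D$. Let $H_j$ be the part of $H(D)$ in $A_j$, plus
$|\partial D|/p$. By Lemma~\ref{lem:H},
\[
H_1\ge c\Nd+|\partial D|/p,\qquad H_j\le C(jr)^3(\Nd+|\partial D|).
\]
For any fixed $C'$ there is therefore $j\le r^{C'+1}$ with
$H_{j+2}\le(1+r^{-C'})H_j$. Let $A$ be the particles outside $A_{j+1}$. If
$C'$ is large, \eqref{eq:coarse} gives
\begin{equation}\label{eq:split}
H(D)\ge\half H_{j+2}+\sum_{x\in A}\varepsilon_r(x)-|\partial D|/p .
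\end{equation}
The term $\half PH_{j+2}$ pays for a fixed multiple of $p\Nd$, and of the wild
gaps and the squared tilts of chains in $A_{j+2}$. The tame gaps and the terms
$3/(2p)$ in $A_{j+2}$ total at most $p^{1/2}(\Nd+|\partial D|)$.

Now expand $P\sum\varepsilon_r$ by \eqref{eq:ex}. Every chain not contained in
$A_{j+2}$ contributes the linear term $p\xi$. Each bond lies in $r$ chains, so
by \eqref{eq:xi} these terms supply the remaining gaps, together with
$c\Omega/p$. If every $\xi$ were $1/(2p)$, the terms $Pq_X$ would contribute
\[
2p\Bigl(\bigl(1+\tfrac1{2p}\bigr)^3-1-\tfrac3{2p}\Bigr)\ge\frac3{2p}
\]
for each particle. The error in this substitution is at most
$C(|\xi-\frac1{2p}|+p|\xi-\frac1{2p}|^2)$ for each chain. This is at most
\[
\frac Cp\bigl(|g-\half|+|g-\half|^2\bigr)+C\delta_0(p\xi-g).
\]
The last term takes only a small part of the contribution of the tilt. Summed
over tame chains, the first term is at most $CJ\Delta/p$. Summed over the
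other chains, it is at most $CrJ^2/p+C\delta_0g$ for each wild bond of gap
$g$. This is less than half of that gap.
\end{proof}

Divide $D$ into boxes $Q$ with sides between $\ell$ and $2\ell$. From now on
$N,\Theta,\Delta,Y$ and the other quantities refer to the configuration in one
box. In passing from $D$ to the boxes, $\Theta$ and $Y$ can only decrease. The
loss in $\Delta$ is at most $CJr\ell^2$ per box, and
$J^2r\ell^2/p=o(m^{-12}|Q|/p)$.

\subsection{Labels}
A \emph{labeling} assigns distinct points of $\Lambda$, of norm at most
$n/20$, to some particles in sound sites of $Q$. Let $G$ be the set of labels.
Let $E$ consist of the tame bonds whose labels differ by the direction of the
bond, reflected by $\theta$ if the sign is $-$. Let $\cut(\omega)$ be the
least value, over all labelings, of
\[
(\text{number of unlabeled particles})+6|G|-|E| .
\]

\begin{lem}\label{lem:box}
With $\Delta_+=\max(0,\Delta-k^{-2/3}|Q|)$ and a suitable $C$,
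\[
\int(p^3e^{-\sigma})^N\exp\bigl(-\Theta+r^{-2}\Delta_+-C\cut(\omega)\log p\bigr)\,d\omega\le C .
\]
\end{lem}

\begin{proof}
Place the origin in $Q$. A graph is determined by its missing edges. So there
are at most $p^{Cj}$ choices of graph, signs, and number of unlabeled
particles with $\cut(\omega)=j$. The unlabeled particles contribute at most
$p^{Cj}$ to the integral.

For a particle $x$ with label $z$, put $u(z)=p(x-z)$, or $p(\theta x-z)$ if
its sign is $-$. The Jacobian cancels the factor $p^3$, and $g_e(u)$ is the
gap of the bond. Tame chains not contained in $E$ contribute at most $CrJj$ to
$\Delta$. Apply both forms of Lemma~\ref{lem:moment}, using
$e^{\max(0,y)}\le1+e^y$ and $CJ/k\le k^{-2/3}$. Then sum over $j$.
\end{proof}

We construct labelings by rounding. On $\R^3/\Lambda_*$ define the characters
\[
f_a(v)=\frac{\langle2a,v\rangle}{1+1/(2p)}\in\R/\Z\quad(a\in S^+),
\qquad F=2(f_{a_1},f_{a_2},f_{a_3}).
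\]
The kernel of $F$ is finite. Tile space by the $\Lambda_*$-translates of a
parallelepiped whose boundary avoids this kernel. Shift the tiling by a random
vector, uniform in a small ball.

Let $\psi$ be an affine map with $|\nabla\psi|\le Cm^{14}/p$. Label a particle
$x$ of sign $+$ by the tile containing $x-\psi(x)$. A bond with vector $v$
near $a$ gets the wrong difference of labels with probability at most
$C(|v-a_*|+|\nabla\psi|)$. The probability is zero if, at one end,
$x-\psi(x)$ is within $c$ of $\ker F$.

Erase all labels within a bounded distance of a wrong bond, a defect, or
$\partial Q$. The remaining labels are distinct, since two particles with the
same label would be joined by a short path of bonds, one of them wrong.
Particles of sign $-$ are treated in the same way after reflection, with their
labels translated far away.

Taking $\psi=0$ gives
\[
\cut(\omega)\le C\Bigl(\ell^2+\Nd+\#\{\text{wild bonds}\}
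+\frac{J|Q|+\sqrt{\Omega_1|Q|}}p\Bigr).
\]
Since $J=\log^2p$ and $\Omega_1\le m^{13}pY$, it follows that
\begin{equation}\label{eq:crude}
\cut(\omega)\log p=o\bigl(Y+m^{14}|Q|/p\bigr).
\end{equation}

\subsection{Quiet Boxes}
The bound \eqref{eq:crude} is too weak when the surplus is small. Call $Q$
\emph{quiet} if
\[
Y\le m^{14}|Q|/p\qquad\text{and}\qquad\Delta\le k^{-1/2}|Q| .
\]
We show that a quiet box is close to a single lattice. The argument combines
\eqref{eq:rigid} with random sampling, in the manner of the linearity test
\cite{BLR}.

\begin{lem}\label{lem:quiet}
If $Q$ is quiet, then
\[
\cut(\omega)\log p\le o(Y)+m^{-12}|Q|/p .
\]
Moreover, all but $C(m^4\sqrt{\Omega/|Q|}+m^{-11})|Q|$ sites of $Q$ are calm,
as judged from the particles in $Q$.
\end{lem}

\begin{proof}
We have $\Nd\le Cm^{53}p$. By the isoperimetric inequality, all but $p^{1.6}$
of the sites considered are sound with one sign, say $+$. Call the others
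\emph{stray}. For $y$ in a site which is not stray, let
$\phi(y)\in\R^3/\Lambda_*$ be the class of the nearest particle. Put $\phi=0$
on stray sites.

Let $s$ be a multiple of $r$ close to $p/m^{70}$. We write $\|\cdot\|$ for the
distance to zero in a torus. We write $\av$ for $|Q|^{-1}$ times the integral
over those $y$ for which all points involved are at least $s$ from
$\partial Q$.

Since $\Omega_1\le m^{27}|Q|$, the bond vectors satisfy
\begin{equation}\label{eq:bonds}
\sum_{\text{bonds}}|v-a_*|\le\frac{Cm^{14}|Q|}p,\qquad
\sum_{\text{tame bonds}}|v-a_*|^2\le\frac{Cm^{28}|Q|}{p^2}.
\end{equation}
The first sum, plus $Cp^{1.6}$, bounds the total variation of $\phi$ up to a
constant factor. Hence
\begin{equation}\label{eq:tv}
\av\|\phi(y+w)-\phi(y)\|\le Cm^{14}|w|/p .
\end{equation}
Along chains we have the better bounds
\begin{align}
\av\|\phi(y+ra_*)-\phi(y)\|&\le C\bigl(k^{-1/2}+\sqrt{\Omega/|Q|}\bigr)r/p,\label{eq:vec}\\
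\av\|f_a\phi(y+ra_*)-f_a\phi(y)\|&\le Ck^{-1/2}r/p .\label{eq:long}
\end{align}
To see this, follow the chain in direction $a$ from the particle nearest to
$y$. Its end is displaced from the ideal position by $r(g-\half)/p$ along $a$,
and by $r\tau/p$ across. Only the first displacement affects $f_a$. The sum of
$|g-\half|$ over all chains is at most $Ck^{-1/2}|Q|$, since the wild bonds
add only $CrY$ to $\Delta$.

If both displacements are at most $1$, the end is a bounded number of bonds
from the particle nearest to $y+ra_*$. By \eqref{eq:bonds}, these bonds add
$Cm^{14}/p$ on average. By Markov's inequality, the fraction of $y$ with a
larger displacement is at most $C(k^{-1/2}r/p+m^{14}r^2/p^2)$. A stray site
interferes for a fraction at most $Crp^{-1.4}$. All these errors are at most
$Ck^{-1/2}r/p$. This proves \eqref{eq:vec} and \eqref{eq:long}.

We first treat calmness. A vector $w$ of length at most $2R$ is a sum of
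$O(R/r)$ steps $ra_*$ and a remainder of length $O(r)$. Thus, away from a
margin of width $CR$, the average of $\|\phi(y+w)-\phi(y)\|$ is at most
$Cm^2(k^{-1/2}+\sqrt{\Omega/|Q|})$. If a site is not calm, then in its cube
either a fraction $c\delta$ of the sites are stray, or the mean of
$\|\phi(y)-\phi(y')\|$ is at least $c\delta^2$. Markov's inequality gives the
second assertion of the lemma, since $R/\ell=m^{-11}$.

For the first assertion, choose a random translate of $s\Lambda_*$. Its part
in $Q$, away from a margin of width $Cs$, is the \emph{frame}. It has $O(M^3)$
edges, where $M=\ell/s$ is about $m^{83}$. By \eqref{eq:long},
\eqref{eq:tv} and Markov's inequality, we can choose the frame so that the
following hold.
\begin{enumerate}
\item On every edge, of direction $a$ say, $f_a\phi$ changes by at most
$CM^3k^{-1/2}$.
\item The mean change of $\phi$ along an edge is at most $Cm^{-56}$.
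\item The mean distance between $\phi(y)$ and the value at the nearest frame
vertex is at most $Cm^{-56}$.
\end{enumerate}

The identity \eqref{eq:rigid} has integer coefficients, so it also holds for
$\R/\Z$-valued functions. By (1), all second differences of $F\phi$ on the
frame are at most $CM^3k^{-1/2}$. Hence $F\phi$ is within
$CM^5k^{-1/2}\le Cm^{-56}$ of an affine function on the frame. By (2), its
increments per step are at most $Cm^{-56}$. We may thus write it as $F\psi$,
where $\psi$ is a real affine map with
$|\nabla\psi|\le Cm^{-56}/s\le Cm^{14}/p$.

By (3), all but $Cm^{-56}|Q|$ particles have $x-\psi(x)$ within $c$ of
$\ker F$. Round with this $\psi$, leaving the stray sites unlabeled. Only
bonds between exceptional particles can be wrong. By \eqref{eq:bonds} and the
Cauchy--Schwarz inequality, the expected number of wrong tame bonds is at most
$Cm^{-28}m^{14}|Q|/p$. Therefore
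\[
\cut(\omega)\le C\bigl(\ell^2+p^{1.6}+\#\{\text{wild bonds}\}+m^{-14}|Q|/p\bigr).
\]
Since $\ell^2\le m^{-13}|Q|/p$, the assertion follows.
\end{proof}

\subsection{The Simplification}
\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Apply Lemma~\ref{lem:energy}. If $c_1$ is small, half of $cY$ pays for the
defect part of $c_1p\,\pi(D)$. Also $\zeta^Ne^{-3N/(2p)}=(p^3e^{-\sigma})^N$.
Now pass to the boxes. Let $N'$ be the number of sites of $Q$ not known to be
calm from the particles in $Q$. By Lemma~\ref{lem:box}, it suffices to show
that in each box
\[
C\cut(\omega)\log p+\frac{CJ}p\Delta+c_1p\kappa N'
\le cY+r^{-2}\Delta_++\frac{C|Q|}{m^{12}p}.
\]

The term $CJ\Delta/p$ is at most $\half r^{-2}\Delta_++CJk^{-2/3}|Q|/p$.
Suppose that $Q$ is not quiet. Then $Y$ or $r^{-2}\Delta_+$ exceeds
$m^{14}|Q|/p$. The inequality follows from \eqref{eq:crude} and
$p\kappa N'\le m^{-10}|Q|/p$.

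If $Q$ is quiet, Lemma~\ref{lem:quiet} bounds the first term. It also gives
\[
p\kappa N'\le\frac Cp\Bigl(m^{-6}\sqrt{\Omega|Q|}+m^{-21}|Q|\Bigr)
\le\frac Cp\bigl(\Omega+m^{-12}|Q|\bigr).
\]
Since $\Omega/p\le Y$, the inequality holds when $c_1$ is small.
\end{proof}

\section{Gluing}\label{sec:glue}
We prove Proposition~\ref{prop:glue}, taking the sign $+$.

\subsection{Filling a Region}
Let $D$ be a union of sites, of diameter at most $CL$. Let $A$ be a linear map
within $C/h$ of $(1+\frac1{2p})I$. Let $G$ be a set of points of a translate
of $A\Lambda$ in $D$, including all those farther than $3$ from $\partial D$.
We \emph{fill} $D$ by placing one particle within $p^{-0.1}$ of each point of
$G$.

Write the displacements as $u/p$. The hard-core constraints are then those of
Lemma~\ref{lem:lower}, with
\[
\gamma_a=p(\langle a,Aa\rangle-1),\qquad
\sum_a\gamma_a=2p\operatorname{tr}(A-I).
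\]
Let $H_G$ be the total excess of the cells with all vertices in $G$. Moving an
interior particle changes neither their total volume nor their total solid
angle. Hence
\[
PH_G=2p(\det A-1)|G|+O(p^{0.9})|\partial D| .
\]
By Lemma~\ref{lem:lower}, the integral of $\zeta^Ne^{-PH_G}$ over these
fillings has logarithm at least
\[
|G|\Bigl(\frac3{2p}+2p\operatorname{tr}(A-I)-2p(\det A-1)
-C|\gamma-\half|^{3/2}-p^{-1.1}\Bigr)-o(p)|\partial D| .
\]
In general this is at least
\begin{equation}\label{eq:fill}
-Cm^{-3/2}|D|-o(p)|\partial D| .
\end{equation}
If $A=(1+\frac1{2p})I$, then $\gamma_a=\half$ and the terms of order $1$ and
$1/p$ cancel. We may then replace $m^{-3/2}$ by $p^{-1.1}$.

Fill a cube $U$ of side $L$ with $\Lambda_*$, using every point whose ball of
radius $p^{-0.1}$ lies in the cube. All plaquettes are flush, $\pi(U)=0$, and
$H(U)\le H_G$. Since $p^{-1.1}L=o(p)$, this proves the last assertion of the
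proposition.

\subsection{Filling the Layer}
Each plaquette is the base of a box of height $h$ between $U$ and $O$. Divide
the rest of the layer into pieces of diameter at most $L$, with total surface
area $O(R/L)|\partial U|$. Fill these pieces with $\Lambda_*$, omitting the
points within $2$ of their boundaries. Do the same for the boxes over the
plaquettes counted in $b$.

Consider any other box, and let $\nu$ be the unit normal pointing from $U$ to
$O$. Its two ends are flush with translates $\Gamma$ and $\Gamma'$ of
$\Lambda_*$. Let $C_3$ be a large constant. Choose a bounded vector $w$ with
$\Gamma+w+2C_3\delta\nu=\Gamma'$. Move each point of $\Gamma$ at height $y$
above the base by
\[
C_3\delta\nu+yw/h .
\]
The new lattice is $\Gamma$ pushed slightly into the box at one end, and
$\Gamma'$ pushed slightly into the box at the other. Let $G$ consist of its
points which are at least $2$ from the lateral faces, and whose ball of radius
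$p^{-0.1}$ lies in the box and conflicts with no particle of $U$ or $O$. Fill
the box using $G$.

We check that no defect appears near an aligned site of the base, away from
the lateral faces. Let $x$ be a nearby point of $\Gamma$. If it has a particle
in $U$, its image is excluded from $G$. If it has none, its height is at least
$-\delta$, so the ball about its image lies in the box. Suppose then that the
neighboring point $x-a$ has a particle in $U$. That point has height at most
$\delta$, so $\langle a,\nu\rangle\ge-3\delta$. By \eqref{eq:generic}, it
follows that $\langle a,\nu\rangle\ge c$. The shift $C_3\delta\nu$ therefore
opens this bond by more than the displacements can close it, and the image of
$x$ belongs to $G$.

Thus the particles on the two sides together form a copy of $\Gamma$ with
displacements $O(\delta)$. The sites there are sound, and have $H=O(\delta)$.
The same holds at the other end.

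\begin{proof}[Proof of Proposition~\ref{prop:glue}]
We restrict the integral to these fillings. Compare $W(T)$ with $W(U)+W(O)$
plus the terms $PH_G$ of all the filled regions. The difference is at most the
sum of the following.
\begin{enumerate}
\item The aligned parts of the ends contribute $Cp\delta|\partial U|$.
\item All other surfaces of the filled regions contribute $C(p+t)$ per unit
area. Their area is at most $Cb+C(\sqrt\delta+h/R+R/L)|\partial U|$.
\item The penalties for sites that are not calm, within $CR$ of the layer,
contribute $Ct\kappa R|\partial U|$.
\end{enumerate}
The total is at most $(p+t)(Cb+o(1)|\partial U|)$. The layer has volume at
most $Cmp|\partial U|$. So by \eqref{eq:fill}, the product of the integrals
over the filled regions has logarithm at least $-o(p)|\partial U|$. This
completes the proof.
\end{proof}

\end{document}
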